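\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks

\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\lam{\lambda}
\def\Lam{\Lambda}
\def\KS{\lambda_{\mathrm{KS}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}

\begin{document}
\title{The fewest independent sets in graphs of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $d\ge3$, random $d$-regular graphs asymptotically have
the fewest independent sets among all $d$-regular graphs of large girth. This
answers the minimization question of Perarnau and Perkins in the limit of large
girth, with an error exponentially small in the girth.

The result follows from a general inequality. On every graph of large girth,
whatever its degrees, the Bethe approximation is asymptotically a lower bound on
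the logarithm of the independence polynomial at every fugacity $\lam\le15.66$.
This is false for $\lam\ge15.68$. For maximum degree $3$, $4$ and $5$ we find the
exact threshold; for cubic graphs it is $14+10\sqrt2$. As an application we prove
the replica symmetric formula for the number of independent sets in $G(n,c/n)$
for every $c>0$.
\end{abstract}

\maketitle

\section{Independent sets in graphs of given girth}

Let $\mathcal I(G)$ be the collection of independent sets of a graph $G$, and let
\[ P_G(\lam)=\sum_{J\in\mathcal I(G)}\lam^{|J|} \]
be its \emph{independence polynomial}, the partition function of the hard-core
model at fugacity $\lam>0$. Among $d$-regular graphs,
$\frac1{|V(G)|}\log P_G(\lam)$ is largest for $K_{d,d}$, by theorems of Kahn,
Galvin--Tetali and Zhao~\cite{Kahn,GT,Zhao}. It is smallest for $K_{d+1}$, by a
theorem of Cutler and Radcliffe~\cite{CR}. Both graphs are full of short cycles,
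and Perarnau and Perkins~\cite{PP} asked what happens when these are forbidden.

\begin{question}[\cite{PP}]\label{q:main}
How few, and how many, independent sets can a $d$-regular graph of girth at
least $g$ have?
\end{question}

They showed that the Petersen graph is the minimizer for $(d,g)=(3,4)$ and that
the Heawood graph is the maximizer for $(d,g)=(3,5)$. Computations of Cambie and
Jooken~\cite{CJ} suggest that the exact minimizers follow no simple pattern, even
for $(d,g)=(4,4)$. It is therefore natural to ask for the answer as the girth
grows. Put
\[
m_{d,g}(\lam)=\inf_G\frac{\log P_G(\lam)}{|V(G)|},\qquad
m_d(\lam)=\lim_{g\to\infty}m_{d,g}(\lam),
\]
where the infimum is over $d$-regular graphs of girth at least $g$. The value
predicted by the infinite $d$-regular tree is
\[
\varphi_d(\lam)=\log(1+p)-\frac d2\log(1-p^2),
\qquad\text{where } p\in(0,1)\text{ solves } p=\lam(1-p)^d .
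\]

Below the uniqueness threshold $\lam_c(d)=(d-1)^{d-1}/(d-2)^d$, correlation decay
shows that all $d$-regular graphs of large girth have approximately the value
$\varphi_d(\lam)$~\cite{BG,Weitz}. At $\lam=1$ this covers only $d\le5$. Above
$\lam_c(d)$ the value depends on the global structure of the graph. Sly and
Sun~\cite{SS} showed that bipartite graphs of large girth have a limit larger
than $\varphi_d(\lam)$. By Zhao's inequality $P_G^2\le P_{G\times K_2}$, their
limit answers the maximization half of Question~\ref{q:main} as $g\to\infty$.

For the minimization half, the best general bounds we know of are those of
Davies, Jenssen, Perkins and Roberts~\cite{DJPR} and of Buys, van den Heuvel and
Kang~\cite{BHK}. They show that a triangle-free $d$-regular graph has at least
$\exp\big((1+o(1))\frac{\log^2d}{2d}|V(G)|\big)$ independent sets. The bound
of~\cite{BHK} is sharp to several terms as $d\to\infty$, but neither bound
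determines $m_d(1)$ for a fixed $d$.

\subsection{Regular graphs}

Our first result determines $m_d(1)$ for every $d$.

\begin{theorem}\label{thm:count}
For all $d\ge3$ and $g\ge4$,
\[
\big(1-14\cdot3^{-\lfloor g/2\rfloor}\big)\varphi_d(1)\le m_{d,g}(1)\le\varphi_d(1).
\]
The lower bound holds for $\frac1{|V(G)|}\log|\mathcal I(G)|$ whenever $G$ has
girth at least $g$ and average degree at most $d$.
\end{theorem}

The upper bound comes from random regular graphs, which are thus asymptotically
extremal. At large fugacity the value $\varphi_d$ is no longer correct. To
describe the transition, let
\[
\Lam(p)=\frac{p}{(1-p)^{1+1/p^2}},\qquad
\KS(d)=\Lam\Big(\frac1{\sqrt{d-1}}\Big),\qquad
\lam_*=\min_{0<p<1}\Lam(p)=15.664\ldots
\]
The number $\KS(d)$ is the \emph{Kesten--Stigum threshold}: the fugacity at which
the solution of $p=\lam(1-p)^d$ satisfies $(d-1)p^2=1$. Its first values are
\[
\KS(3)=14+10\sqrt2,\quad \KS(4)=9+\tfrac{21}{4}\sqrt3,\quad \KS(5)=16,\quad
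\KS(6)=15.673\ldots
\]

\begin{theorem}\label{thm:threshold}
Let $d\ge3$.
\begin{enumerate}
\item If $\lam\le\lam_*$, then $m_d(\lam)=\varphi_d(\lam)$.
\item If $\lam>\KS(d)$, then $m_d(\lam)<\varphi_d(\lam)$.
\item For $d\in\{3,4,5\}$, we have $m_d(\lam)=\varphi_d(\lam)$ if and only if
$\lam\le\KS(d)$.
\end{enumerate}
\end{theorem}

For comparison, $\lam_c(3)=4$, and $\lam_c(d)\sim e/d$ as $d\to\infty$.

\subsection{The Bethe approximation}

Both theorems follow from an inequality for arbitrary graphs. Write
$\eta(a)=-a\log a$ and $h(a)=\eta(a)+\eta(1-a)$. For $a,b\ge0$ with $a+b\le1$, let
\[ I(a,b)=\eta(1-a)+\eta(1-b)-\eta(1-a-b). \]
This is the mutual information between the indicators of two disjoint events of
probabilities $a$ and $b$, so $I(a,b)\ge0$. Call $x\in[0,1]^{V(G)}$
\emph{feasible} if $x_u+x_v\le1$ for every edge $uv$. The \emph{Bethe functional}
and the \emph{Bethe approximation} to $\log P_G(\lam)$ (see~\cite{YFW}) are
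\[
B_G(x)=\sum_{v\in V(G)}\big(x_v\log\lam+h(x_v)\big)-\sum_{uv\in E(G)}I(x_u,x_v),
\qquad
\beta(G)=\max_{x\text{ feasible}}B_G(x).
\]

Ruozzi~\cite{Ruozzi} proved that $\log P_G(\lam)\ge\beta(G)$ when $G$ is
bipartite. This fails already for odd cycles. Our main theorem says that it holds
for all graphs, up to a relative error that is exponentially small in the girth.

\begin{theorem}\label{thm:main}
Suppose that either
\begin{enumerate}
\item[(a)] $\Delta=\infty$ and $\lam<\lam_*$, or
\item[(b)] $\Delta\in\{3,4,5\}$ and $\lam<\KS(\Delta)$.
\end{enumerate}
There are $C>0$ and $\theta<1$, depending only on $\lam$ and $\Delta$, such that
for every integer $R\ge0$ and every graph $G$ of girth at least $2R+4$ and
maximum degree at most $\Delta$,
\[ \beta(G)\le(1+C\theta^R)\log P_G(\lam). \]
For $\lam=1$ and $\Delta=\infty$ one can take $C=3/2$ and $\theta=1/3$.
\end{theorem}

Theorem~\ref{thm:threshold}(2) shows that the ranges in (b) are optimal. It also
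shows that $\lam_*=15.664\ldots$ in (a) cannot be replaced by any number larger
than $\KS(6)=15.673\ldots$. A few short cycles do no harm.

\begin{cor}\label{cor:few}
Let $\lam,\Delta$ be as in Theorem~\ref{thm:main}. If $G_n$ has $n$ vertices,
maximum degree at most $\Delta$, and $o(n)$ cycles of each fixed length, then
$\log P_{G_n}(\lam)\ge\beta(G_n)-o(n)$.
\end{cor}

\subsection{Sparse random graphs}

Since Theorem~\ref{thm:main} places no restriction on the degrees, it applies to
the Erd\H os--R\'enyi graph. The limit of $\frac1n\log P_{G(n,c/n)}(\lam)$ is
known to exist~\cite{BGT}. We show that it is given by the replica symmetric
formula of statistical physics.

\begin{theorem}\label{thm:ER}
Let $c>0$ and $\lam<\lam_*$. Given a probability measure $\mu$ on
$[0,\frac\lam{1+\lam}]$, let $p_1,p_2,\dots$ be independent samples from $\mu$,
let $N$ be an independent Poisson variable of mean $c$, and put
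$r=\lam\prod_{i=1}^N(1-p_i)$. There is a $\mu$ for which $r/(1+r)$ has law $\mu$.
For any such $\mu$,
\[
\frac1n\log P_{G(n,c/n)}(\lam)\longrightarrow
\Phi(\mu):=\E\log(1+r)-\frac c2\,\E\log(1-p_1p_2)
\]
in probability.
\end{theorem}

Section~\ref{sec:method} outlines the method. We prove Theorem~\ref{thm:main} and
Corollary~\ref{cor:few} in Section~\ref{sec:main}, Theorems~\ref{thm:count}
and~\ref{thm:threshold} in Section~\ref{sec:regular}, and Theorem~\ref{thm:ER} in
Section~\ref{sec:ER}. Section~\ref{sec:ext} describes what remains open.

\section{On the method and related work}\label{sec:method}

The occupancy method of~\cite{PP,DJPR} samples from the hard-core model and
optimizes over what can be seen near a random vertex. We argue instead by
induction, using the recurrence
\begin{equation}\label{eq:rec}
P_G(\lam)=P_{G-v}(\lam)+\lam P_{G-N[v]}(\lam),
\end{equation}
where $N[v]$ consists of $v$ and its neighbors. This is the approach of Buys, van
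den Heuvel and Kang~\cite{BHK}, which goes back to Shearer~\cite{Shearer}. Their
induction hypothesis is a function of the order and the average degree. Ours is
$\beta(G)$ itself, and the task is to show that $e^{\beta(G)}$ is, up to a small
error, at most $e^{\beta(G-v)}+\lam e^{\beta(G-N[v])}$.

A maximizer of $B_G$ is a fixed point of belief propagation, so it defines a
Markov chain on the ball around $v$. We condition this chain on the state of $v$,
as in belief propagation guided decimation~\cite{MRS}. This gives feasible
vectors for the two smaller graphs. There is no loss inside the ball. On its
boundary the first order loss vanishes, because we started from a stationary
point, and what is left is a sum of \emph{squared} influences.

Above $\lam_c$ the sum of the influences can grow with the radius. The sum of
their squares, however, decays at every fixed point on every tree when
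$\lam<\lam_*$. We maximize afresh at each step of the induction, so we never have
to follow a fixed point along the process or to show that it is unique.

Bounds at constant fugacity that hold on all trees have appeared before.
Martin~\cite{Martin} proved non-reconstruction on regular trees for
$\lam\le e-1$. Efthymiou, Hayes, \v Stefankovi\v c and Vigoda~\cite{EHSV}, and
then Chen, Yang, Yin and Zhang~\cite{CYYZ}, bounded the spectral independence of
the hard-core model on arbitrary trees, the latter for $\lam<e^2$.
Lemma~\ref{lem:scalar} is an estimate of this kind.

The failure of $\varphi_d$ on random regular graphs above $\KS(d)$ is predicted
by the cavity method~\cite{BKZZ}; see~\cite{CWZ} for recent rigorous work on the
replica symmetric range of these graphs. We include a short proof based on a
spectral obstruction, in the spirit of Backhausz, Szegedy and Vir\'ag~\cite{BSV}.
For other models, Dong and Jain~\cite{DJ} bound the error of the Bethe permanent
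in terms of the girth, and Montanari and Ren~\cite{MR} prove convergence of Ising
free energies under a spectral condition. Theorem~\ref{thm:main} assumes neither
bipartiteness nor a spectral condition.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix $\lam$ and $\Delta$ as in the theorem. Each $p\in(0,1)$ comes with the two
companions
\[ r=\frac p{1-p},\qquad t=-\log(1-p)=\log(1+r), \]
which carry the same subscripts as $p$.

\subsection{Maximizers of the Bethe functional}

We will use the derivatives
\begin{equation}\label{eq:derivs}
\partial_aI(a,b)=\log\frac{1-a}{1-a-b},\qquad
\partial_a^2I(a,b)=\frac b{(1-a)(1-a-b)}.
\end{equation}
The following lemma is standard.

\begin{lemma}\label{lem:BP}
Let $x$ maximize $B_G$. Then $0<x_v<1$ for all vertices and $x_u+x_v<1$ for all
edges. The numbers $p_{uv}=x_u/(1-x_v)$, defined for adjacent $u$ and $v$, satisfy
\begin{align}
\frac{x_v}{1-x_v}&=\lam\prod_{u\sim v}(1-p_{uv}),\label{eq:BP1}\\
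r_{uv}&=\lam\prod_{w\sim u,\ w\ne v}(1-p_{wu}).\label{eq:BP2}
\end{align}
In particular $x_v$ and $p_{uv}$ are at most $\lam/(1+\lam)$.
\end{lemma}

\begin{proof}
Collecting terms, we have
\[
B_G(x)=\sum_v\big(x_v\log\lam+\eta(x_v)-(\deg v-1)\eta(1-x_v)\big)
+\sum_{uv}\eta(1-x_u-x_v).
\]
The function $\eta$ is smooth on $(0,1]$, and $\eta(\eps)/\eps\to\infty$ as
$\eps\to0$. If $x_v=1$, then all neighbors of $v$ have value $0$, and lowering
$x_v$ by $\eps$ changes $B_G$ by $\eta(\eps)+O(\eps)>0$. So all coordinates are
less than $1$. If $x_u+x_v=1$ on some edge, then $0<x_v<1$, and lowering $x_v$
gains at least $\eta(\eps)+O(\eps)$. So no edge constraint is tight. If $x_v=0$,
then raising $x_v$ gains $\eta(\eps)+O(\eps)$.

Hence $x$ is an interior point. By~\eqref{eq:derivs}, the equation
$\partial B_G/\partial x_v=0$ is~\eqref{eq:BP1}. Finally,
$r_{uv}=\frac{x_u}{1-x_u-x_v}=\frac{x_u}{1-x_u}\cdot\frac1{1-p_{vu}}$, so
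\eqref{eq:BP2} follows from~\eqref{eq:BP1} at $u$.
\end{proof}

Taking logarithms in~\eqref{eq:BP1}, we obtain the identity
\begin{equation}\label{eq:vertex}
x_v\log\lam+h(x_v)=-\log(1-x_v)+x_v\sum_{u\sim v}t_{uv}.
\end{equation}
Direct substitution gives its counterpart for edges,
\begin{equation}\label{eq:edge}
I(x_u,x_v)=\log(1-p_{uv}p_{vu})+x_vt_{uv}+x_ut_{vu}.
\end{equation}

\subsection{Decay of squared influences}

In case (a) the parameter $a$ below is $0$, and we read $\Delta a$ and
$(\Delta-1)a$ as $0$.

\begin{lemma}\label{lem:scalar}
There are $a\ge0$ and $0<\theta<1$, with $a=0$ in case (a), such that
\begin{equation}\label{eq:scalar}
p^2\Big(\log\frac\lam r+(\Delta-1)a\Big)\le\theta\,(t+a)
\qquad\text{for all }0<p\le\frac\lam{1+\lam}.
\end{equation}
For $\lam=1$ in case (a), one can take $\theta=1/3$.
\end{lemma}

\begin{proof}
The left side of~\eqref{eq:scalar} divided by $t+a$ is continuous and tends to
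$0$ as $p\to0$. So it suffices to show that this ratio is always less than $1$.
Since $\log r+t/p^2=\log\Lam(p)$, we have to show that
\[
\log\lam<L_a(p):=\log\Lam(p)+\frac a{p^2}-(\Delta-1)a .
\]
In case (a) this is the assumption $\lam<\lam_*$.

In case (b), differentiation gives $p^3L_a'(p)=A(p)-2a$, where
\[
A(p)=\frac{p(1+p)}{1-p}+2\log(1-p),\qquad A'(p)=\frac{-1+4p-p^2}{(1-p)^2}.
\]
Thus $A$ starts at $A(0)=0$, decreases on $(0,2-\sqrt3)$, and increases
afterwards. Let $q=(\Delta-1)^{-1/2}$ and $a=A(q)/2$. As $\Delta\le5$ we have
$q\ge\frac12$, so $2a\ge A(\frac12)=\frac32-2\log2>0$. It follows that $L_a'<0$
on $(0,q)$ and $L_a'>0$ on $(q,1)$. The minimum of $L_a$ is therefore
$L_a(q)=\log\KS(\Delta)>\log\lam$.

For the last statement, $\log z\le(1+z)/3$ for all $z>0$. Hence
$\log(1/r)\le1/(3p)$, and $p^2\log(1/r)\le p/3\le t/3$.
\end{proof}

The same derivative shows that $\Lam$ is minimized at the unique positive root
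$0.4546\ldots$ of $A$, which gives the stated value of $\lam_*$.

Let $x$ be a maximizer of $B_G$ and fix a vertex $v$. For $k\ge1$ define
\[
\Sigma_k=\sum_{v_0,\dots,v_k}\Big(\prod_{i=1}^{k-1}p_{v_iv_{i-1}}^2\Big)
\big(t_{v_kv_{k-1}}+a\big),
\]
where the sum is over non-backtracking walks of length $k$ with $v_0=v$.
By~\eqref{eq:BP2}, for adjacent $u$ and $u'$ we have
\[
p_{uu'}^2\sum_{w\sim u,\ w\ne u'}(t_{wu}+a)
\le p_{uu'}^2\Big(\log\frac\lam{r_{uu'}}+(\Delta-1)a\Big)\le\theta\,(t_{uu'}+a).
\]
Applying this to the last step of each walk, we conclude that
\begin{equation}\label{eq:decay}
\Sigma_{k+1}\le\theta\,\Sigma_k\qquad\text{for all }k\ge1 .
\end{equation}

\subsection{Conditioning on one vertex}

Keep $x$ and $v$ fixed, and put
\[
G_0=G-v,\quad G_1=G-N[v],\quad \nu_0=1-x_v,\quad\nu_1=x_v,\quad
K=\frac{\lam(1+\lam)}{2\log(1+\lam)}.
\]

\begin{lemma}\label{lem:cond}
If $G$ has girth at least $2R+4$, then for $s\in\{0,1\}$,
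\[
s\log\lam+\beta(G_s)\ge\beta(G)+\log\nu_s-K(s-x_v)^2\theta^R\,\Sigma_1 .
\]
\end{lemma}

\begin{proof}
Choose $\rho\in\{R,R+1\}$ with $\rho\equiv s\pmod2$. The vertices within distance
$\rho$ of $v$ induce a tree $T$, which we root at $v$. Every edge leaving $T$
does so from a vertex of depth $\rho$. We write $\sum_{\partial T}$ for a sum
over the edges $uw$ with $u\in T$ and $w\notin T$.

\smallskip
\emph{A Markov chain on $T$.}
Generate a random independent set of $T$ from the root downwards. The root is
occupied with probability $x_v$. A vertex $u$ with parent $u'$ is vacant if $u'$
is occupied, and otherwise it is occupied with probability $p_{uu'}$. Call the
resulting law $\nu$. Since $p_{uu'}(1-x_{u'})=x_u$, the marginals of $\nu$ are
the numbers $x_u$.

Suppose $J$ and $J\cup\{u\}$ are distinct independent sets of $T$. If $u\ne v$,
then
\[
\frac{\nu(J\cup\{u\})}{\nu(J)}=\frac{r_{uu'}}{\prod_w(1-p_{wu})},
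\]
where $w$ runs over the children of $u$ in $T$. If $u=v$, the numerator is
$x_v/(1-x_v)$ instead. By~\eqref{eq:BP1} and~\eqref{eq:BP2}, in both cases the
ratio equals
\[ \lam_u:=\lam\exp\Big(-\sum_{w\sim u,\ w\notin T}t_{wu}\Big). \]
So $\nu(J)=Z^{-1}\prod_{u\in J}\lam_u$ for a normalizing constant $Z$.

Let $\nu'$ be $\nu$ conditioned on the root having state $s$, where $1$ means
occupied. Let $z_u$ be the marginals of $\nu'$. The entropies of the two laws are
\[
H(\nu)=\log Z-\sum_{u\in T}x_u\log\lam_u,\qquad
H(\nu')=\log(Z\nu_s)-\sum_{u\in T}z_u\log\lam_u .
\]
Subtracting,
\begin{equation}\label{eq:gibbs}
H(\nu')-H(\nu)+\sum_{u\in T}(z_u-x_u)\log\lam
=\log\nu_s+\sum_{\partial T}t_{wu}(z_u-x_u).
\end{equation}
Both laws are Markov chains on $T$ supported on independent sets. By the chain
rule,
\begin{equation}\label{eq:chain}
H(\nu)=\sum_{u\in T}h(x_u)-\sum_{uu'\in E(T)}I(x_u,x_{u'}),
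\end{equation}
and the same formula holds for $\nu'$ with $z$ in place of $x$.

\smallskip
\emph{A feasible vector.}
Extend $z$ to $G$ by setting $z_w=x_w$ for $w\notin T$. Inside $T$ we have
$z_u=p_{uu'}(1-z_{u'})$, and so $z_u-x_u=-p_{uu'}(z_{u'}-x_{u'})$. If
$v=v_0,\dots,v_\rho=u$ is the path to a vertex $u$ of depth $\rho$, this gives
\begin{equation}\label{eq:infl}
z_u-x_u=(-1)^\rho(s-x_v)\prod_{i=1}^\rho p_{v_iv_{i-1}}<0,
\end{equation}
where the sign comes from the parity of $\rho$. Hence $z$ satisfies the
constraints on the edges leaving $T$. It satisfies those inside $T$ because it
comes from a random independent set. So $z$ is feasible.

We have $z_v=s$. If $s=1$, then $\rho\ge1$ and $z$ vanishes on the neighbors of
$v$. As $h(0)=h(1)=0$ and $I(0,b)=0$, in both cases
\begin{equation}\label{eq:restrict}
B_G(z)=s\log\lam+B_{G_s}\big(z|_{G_s}\big)\le s\log\lam+\beta(G_s).
\end{equation}

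\smallskip
\emph{The loss on the boundary.}
By~\eqref{eq:gibbs} and~\eqref{eq:chain},
\begin{equation}\label{eq:loss}
B_G(z)-B_G(x)=\log\nu_s-\sum_{\partial T}D_{uw},
\end{equation}
where
\[ D_{uw}=I(z_u,x_w)-I(x_u,x_w)-t_{wu}(z_u-x_u). \]
By~\eqref{eq:derivs}, $t_{wu}$ is the derivative of $I(\cdot,x_w)$ at $x_u$. The
second derivative of $I(\cdot,x_w)$ is increasing, and $z_u<x_u$. Taylor's
theorem therefore gives
\[
D_{uw}\le\frac{(z_u-x_u)^2}2\cdot\frac{r_{wu}}{1-x_u}\le K(z_u-x_u)^2\,t_{wu}.
\]
In the last step we used $1/(1-x_u)\le1+\lam$, $r_{wu}\le\lam$, and the fact that
$r/\log(1+r)$ is increasing.

Each edge leaving $T$ is the last step of a non-backtracking walk of length
$\rho+1$ from $v$. So by~\eqref{eq:infl} and~\eqref{eq:decay},
\[
\sum_{\partial T}D_{uw}\le K(s-x_v)^2\,\Sigma_{\rho+1}
\le K(s-x_v)^2\theta^R\,\Sigma_1 .
\]
Combining this with~\eqref{eq:restrict} and~\eqref{eq:loss} proves the lemma.
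\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C=K\max\{1,\Delta a\}$ and $\eps=C\theta^R$. We prove that
$\beta(G)\le(1+\eps)\log P_G(\lam)$ by induction on the number of vertices. The
hypotheses on $G$ pass to induced subgraphs, and both sides are $0$ when there
are no vertices.

Take a maximizer $x$ of $B_G$ and any vertex $v$, and let
$\gamma=x_v\log\lam+h(x_v)$. By~\eqref{eq:vertex},
\[
\gamma\ge x_v\Big(1+\sum_{u\sim v}t_{uv}\Big),\qquad\text{whereas}\qquad
\Sigma_1\le\Delta a+\sum_{u\sim v}t_{uv}.
\]
Thus $Kx_v\Sigma_1\le C\gamma$. Average the two inequalities of
Lemma~\ref{lem:cond} with weights $\nu_0$ and $\nu_1$. Since
$\sum_s\nu_s\log\nu_s=-h(x_v)$ and $\sum_s\nu_s(s-x_v)^2\le x_v$, we get
\begin{equation}\label{eq:step}
\nu_0\beta(G_0)+\nu_1\beta(G_1)\ge\beta(G)-(1+\eps)\gamma .
\end{equation}
On the other hand, \eqref{eq:rec} and the concavity of the logarithm give
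\[
\log P_G(\lam)\ge\nu_0\log\frac{P_{G_0}(\lam)}{\nu_0}
+\nu_1\log\frac{\lam P_{G_1}(\lam)}{\nu_1}
=\gamma+\sum_{s}\nu_s\log P_{G_s}(\lam).
\]
Multiply by $1+\eps$, and apply the induction hypothesis and~\eqref{eq:step}:
\[
(1+\eps)\log P_G(\lam)\ge(1+\eps)\gamma+\nu_0\beta(G_0)+\nu_1\beta(G_1)\ge\beta(G).
\]
For $\lam=1$ in case (a) we have $C=1/\log2<3/2$ and $\theta=1/3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:few}]
Deleting a vertex cannot increase $P_G(\lam)$. It decreases $\beta(G)$ by at most
$\log(1+\lam)$, because $I\ge0$ and $y\log\lam+h(y)\le\log(1+\lam)$ for all
$y\in[0,1]$. Fix $R$ and delete a vertex from each cycle of length less than
$2R+4$. Theorem~\ref{thm:main} gives
\[
\beta(G_n)\le\log P_{G_n}(\lam)+C\theta^Rn\log(1+\lam)+o(n),
\]
and $R$ is arbitrary.
\end{proof}

\section{Proof of Theorems~\ref{thm:count} and~\ref{thm:threshold}}
\label{sec:regular}

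For $0\le\alpha\le\frac12$ let
\[ \psi(\alpha)=\alpha\log\lam+h(\alpha)-\frac d2I(\alpha,\alpha). \]
This function is strictly concave. Its derivative vanishes at
$\alpha_*=p/(1+p)$, where $p=\lam(1-p)^d$. The identities~\eqref{eq:vertex}
and~\eqref{eq:edge} give $\psi(\alpha_*)=\varphi_d(\lam)$. Evaluating $B_G$ at the
constant vector $\alpha_*$, we see that
\begin{equation}\label{eq:const}
\beta(G)\ge|V(G)|\,\varphi_d(\lam)
\qquad\text{if $G$ has average degree at most $d$.}
\end{equation}

The upper bounds come from the uniformly random $d$-regular graph $G_{n,d}$,
where $dn$ is even. An event holds \emph{with high probability} if its
probability tends to $1$ as $n\to\infty$.

\begin{prop}\label{prop:upper}
Let $d\ge3$. For every $\lam>0$, with high probability
$\frac1n\log P_{G_{n,d}}(\lam)\le\varphi_d(\lam)+o(1)$. If $\lam>\KS(d)$, there
is a $c>0$ such that with high probability
$\frac1n\log P_{G_{n,d}}(\lam)\le\varphi_d(\lam)-c$.
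\end{prop}

\begin{proof}
We use the configuration model, in which the $dn$ half-edges are paired uniformly
at random. The result is simple with probability bounded away from $0$, and
conditioned on being simple it is $G_{n,d}$~\cite{Wormald}. A set $S$ of
$k=\alpha n\le n/2$ vertices is independent with probability
\[
\frac{(dn-dk)!}{(dn-2dk)!}\cdot\frac{(dn-2dk-1)!!}{(dn-1)!!}
=\exp\Big(-\frac{dn}2I(\alpha,\alpha)+O(\log n)\Big),
\]
and larger sets are never independent. So the expected total weight
$\sum\lam^{|S|}$ of the independent sets of size $\alpha n$ is
\begin{equation}\label{eq:first}
\exp\big(n\psi(\alpha)+O(\log n)\big).
\end{equation}
Markov's inequality gives the first statement.

Now let $\lam>\KS(d)$, so that $p\sqrt{d-1}>1$. Choose $j\ge2$ and a closed
interval $U\subset(0,\frac12)$ with $\alpha_*$ in its interior, such that
$q=\alpha/(1-\alpha)$ satisfies
\[ \big(q\sqrt{d-1}\big)^j>4(j+1)\qquad\text{for all }\alpha\in U. \]
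For a set $S$ of size $\alpha n$, put $f=\mathbf 1_S-\alpha$ and
\[
Y_S=\sum_{v_0,\dots,v_j}f(v_0)f(v_j),\qquad
M_S=(j+1)(d-1)^{j/2}\alpha(1-\alpha)n,
\]
where the sum is over all non-backtracking walks of length $j$. Call $S$
\emph{exceptional} if $\alpha\notin U$ or $|Y_S|\le3M_S$. We show that exceptional
independent sets have small expected weight, and that usually there are no
others.

Fix $S$ with $\alpha\in U$ and condition on $S$ being independent. Expose the
pairs along a walk one at a time. With probability $1-O(1/n)$ the walk does not
revisit a vertex. From $S$ it must move to the complement, and from the
complement it moves to $S$ with probability $q+O(1/n)$. The limiting two-state
chain has stationary distribution $(\alpha,1-\alpha)$ and second eigenvalue $-q$.
Therefore the conditional mean of $Y_S$ is
\[ nd(d-1)^{j-1}\alpha(1-\alpha)(-q)^j+O(1), \]
which is at least $4M_S-O(1)$ in absolute value.

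Next expose the whole pairing, starting with the half-edges at $S$. At each step,
exchanging two possible partners gives a bijection between the corresponding
completions. It alters at most two pairs, and so it changes $Y_S$ by
$O_{d,j}(1)$. By Azuma's inequality, the conditional probability that $S$ is
exceptional is $e^{-\Omega(n)}$, uniformly in $\alpha\in U$. We combine this
with~\eqref{eq:first}, and use the strict concavity of $\psi$ for
$\alpha\notin U$. It follows that for some $c>0$ the exceptional independent sets
have expected total weight at most $e^{(\varphi_d(\lam)-2c)n}$ for large $n$.
With high probability their total weight in $G_{n,d}$ is at most
$e^{(\varphi_d(\lam)-c)n}$.

In a simple $d$-regular graph with adjacency matrix $A_G$ we have
$Y_S=f^{\mathsf T}F_j(A_G)f$. Here $F_j$ is the polynomial determined by
\[
F_j\big(2\sqrt{d-1}\cos\vartheta\big)=(d-1)^{j/2}
\Big(\frac{\sin(j+1)\vartheta}{\sin\vartheta}
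-\frac{\sin(j-1)\vartheta}{(d-1)\sin\vartheta}\Big).
\]
So $|F_j|\le3(j+1)(d-1)^{j/2}$ on some open interval containing
$[-2\sqrt{d-1},2\sqrt{d-1}]$. Friedman's theorem~\cite{Friedman} states that,
with high probability, such an interval contains all eigenvalues of $G_{n,d}$ on
the orthogonal complement of the constant vector. The vector $f$ lies in this
complement and has $\|f\|_2^2=\alpha(1-\alpha)n$. Hence with high probability
$|Y_S|\le3M_S$ for every $S$, and all independent sets are exceptional.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:count} and~\ref{thm:threshold}]
For fixed $g$, the graph $G_{n,d}$ has girth at least $g$ with probability
bounded away from $0$~\cite{Wormald}. So Proposition~\ref{prop:upper} gives
$m_{d,g}(\lam)\le\varphi_d(\lam)$ for all $\lam$. For $\lam>\KS(d)$ it gives
$m_{d,g}(\lam)\le\varphi_d(\lam)-c$, with $c$ independent of $g$.

For the lower bounds, apply Theorem~\ref{thm:main} with
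$R=\lfloor g/2\rfloor-2$, together with~\eqref{eq:const}. At $\lam=1$ we have
$C\theta^R\le14\cdot3^{-\lfloor g/2\rfloor}$, and Theorem~\ref{thm:count}
follows. Letting $g\to\infty$ gives $m_d(\lam)=\varphi_d(\lam)$ for
$\lam<\lam_*$, and also for $\lam<\KS(d)$ when $d\le5$. The endpoints follow
because $m_d$ is nondecreasing and $\varphi_d$ is continuous.
\end{proof}

\section{Proof of Theorem~\ref{thm:ER}}\label{sec:ER}

The map taking $\mu$ to the law of $r/(1+r)$ is weakly continuous on the compact
convex set of probability measures on $[0,\frac\lam{1+\lam}]$. It has a fixed
point by the Schauder--Tychonoff theorem. Let $\mu$ be any fixed point.

\subsection{The upper bound}

For $0<b<1$, let
\[
Z_b(G)=\sum_{\sigma\in\{0,1\}^{V(G)}}\lam^{|\sigma|}
\prod_{uv\in E(G)}(1-b\sigma_u\sigma_v).
\]
The interpolation bound of Franz and Leone~\cite{FL}, in the form proved by
Panchenko and Talagrand~\cite{PT}, applies to this interaction. It gives
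\[
\limsup_{n\to\infty}\frac1n\E\log Z_b(G(n,c/n))\le
\E\log\Big(1+\lam\prod_{i=1}^N(1-bp_i)\Big)-\frac c2\E\log(1-bp_1p_2).
\]
Since $P_G(\lam)\le Z_b(G)$, letting $b\to1$ shows that
$\limsup\frac1n\E\log P_{G(n,c/n)}(\lam)\le\Phi(\mu)$. As $\log P_G(\lam)\ge0$,
it remains to prove that $\frac1n\log P_{G(n,c/n)}(\lam)\ge\Phi(\mu)-o(1)$ with
high probability. By Corollary~\ref{cor:few}, it is enough to find a feasible
vector whose Bethe functional is close to $n\Phi(\mu)$.

\subsection{A fixed point on the Poisson tree}

Let $\mathcal T$ be the Galton--Watson tree with Poisson$(c)$ offspring and root
$o$. Since $\mu$ is a fixed point, Kolmogorov's extension theorem gives random
labels $(p_u)_{u\in\mathcal T}$ with the following two properties. First,
$r_u=\lam\prod_w(1-p_w)$, with the product over the children of $u$. Second,
given the tree up to depth $L$, the labels at depth $L$ are independent with law
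$\mu$. The next lemma says that these labels are \emph{endogenous}, in the
terminology of~\cite{AB}.

\begin{lemma}\label{lem:endo}
There is a measurable function $F$ on rooted trees such that $p_o=F(\mathcal T)$
almost surely.
\end{lemma}

\begin{proof}
Condition on the tree up to depth $L$, and view $\ell=\log r_o$ as a function of
the numbers $t_w$ at depth $L$. Since $dt/d\log r=p$, we have
$|\partial\ell/\partial t_w|=\pi_w$, where $\pi_w$ is the product of $p_u$ over
the vertices strictly between $o$ and $w$. The proof of~\eqref{eq:decay}, with
$a=0$, shows that
\[
\sum_{w\text{ at depth }L}\pi_w^2t_w\le\theta^{L-1}\deg(o)\log(1+\lam).
\]

Let one coordinate $t_w$ vary over $[0,\log(1+\lam)]$. At the $i$th ancestor of
$w$, the quantity $\log r$ varies by at most
$(\frac\lam{1+\lam})^{i-1}\log(1+\lam)$, and hence so does $\log p$. So $\pi_w$
varies by a factor of at most $(1+\lam)^{1+\lam}$. If primes denote the values
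after resampling $t_w$, it follows that
\[
(\ell-\ell')^2\le K_1\big(\pi_w^2t_w+(\pi_w')^2t_w'\big),
\]
where $K_1$ depends only on $\lam$. By the Efron--Stein inequality, the expected
conditional variance of $\ell$ is at most $K_1\theta^{L-1}c\log(1+\lam)$. This
tends to $0$ as $L\to\infty$, so $\ell$ is determined by $\mathcal T$.
\end{proof}

For an edge $uv$ of $\mathcal T$, let $p_{uv}$ be the value of $F$ on the
component of $u$ in $\mathcal T-uv$, rooted at $u$. The tree $\mathcal T$ is
unimodular, and the two components seen from a typical edge are independent
copies of $\mathcal T$ (see~\cite{AL}). Hence~\eqref{eq:BP2} holds almost surely
on all edges. Define $x_v$ by~\eqref{eq:BP1}. Then
\[ x_u=\frac{p_{uv}(1-p_{vu})}{1-p_{uv}p_{vu}} \]
for every edge $uv$. This gives $p_{uv}=x_u/(1-x_v)$ and $x_u+x_v<1$, so
\eqref{eq:vertex} and~\eqref{eq:edge} apply. By unimodularity,
$\E\sum_{u\sim o}x_ot_{uo}=\E\sum_{u\sim o}x_ut_{ou}$, and therefore
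\begin{equation}\label{eq:RS}
\E\Big[x_o\log\lam+h(x_o)-\frac12\sum_{u\sim o}I(x_o,x_u)\Big]=\Phi(\mu).
\end{equation}

\subsection{The lower bound}

Let $x_v^L$ be the function of the ball of radius $L$ around $v$ which, at the
root, is the conditional expectation of $x_o$ given this ball. Set it to $0$ if
the ball is not a tree. Put $y_v^L=x_v^L$ if $x_v^L+x_u^L\le1$ for all $u\sim v$,
and $y_v^L=0$ otherwise. This rule defines a feasible vector $y^L$ on any graph.

On $\mathcal T$ we have $x^L\to x$ almost surely, by martingale convergence. The
edge constraints are strict for $x$, so $y^L\to x$ as well. The expression inside
the expectation in~\eqref{eq:RS} is $O(1+\deg o)$ for every feasible vector. By
dominated convergence, its expectation $\Phi_L$ for $y^L$ tends to $\Phi(\mu)$.

The graph $G(n,c/n)$ converges locally in probability to $\mathcal T$, and its
degrees are uniformly integrable. So $\frac1nB_{G(n,c/n)}(y^L)\to\Phi_L$ in
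probability for each fixed $L$. The expected number of cycles of each fixed
length is bounded. Corollary~\ref{cor:few} now gives
$\frac1n\log P_{G(n,c/n)}(\lam)\ge\Phi_L-o(1)$ with high probability. Letting
$L\to\infty$ completes the proof of Theorem~\ref{thm:ER}.

\section{Extensions}\label{sec:ext}

\subsection{Larger fugacities}

Theorem~\ref{thm:threshold} does not determine $m_d(\lam)$ above the threshold.
For $d\ge6$ it also leaves open the interval between $\lam_*$ and $\KS(d)$. Our
proof bounds the influences at all fixed points on all subgraphs, including
$6$-regular ones, so for $d\ge6$ it cannot pass $\KS(6)$. Random graphs may
nevertheless remain extremal.

\begin{question}
Is $m_d(\lam)=\lim_{n\to\infty}\frac1n\E\log P_{G_{n,d}}(\lam)$ for all $d\ge3$
and all $\lam>0$?
\end{question}

Letting $\lam\to\infty$, a positive answer would imply that $d$-regular graphs of
sufficiently large girth have independence ratio at least $(2-o(1))(\log d)/d$.
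This is twice Shearer's bound~\cite{Shearer}.

\subsection{Fixed girth}

We have not identified the exact minimizer for any fixed girth. Perarnau and
Perkins~\cite{PP} conjecture that Moore graphs of odd girth are minimizers
whenever they exist. This suggests that the gap in Theorem~\ref{thm:count} should
decay with the degree as well as with the girth, roughly as the reciprocal of the
Moore bound.

\begin{question}
For fixed even $g\ge4$, is $\varphi_d(1)-m_{d,g}(1)\le d^{-g/2+o(1)}$ as
$d\to\infty$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AB} D.~Aldous and A.~Bandyopadhyay.
A survey of max-type recursive distributional equations.
\emph{Ann. Appl. Probab.}, 15:1047--1110, 2005.

\bibitem{AL} D.~Aldous and R.~Lyons.
Processes on unimodular random networks.
\emph{Electron. J. Probab.}, 12:1454--1508, 2007.

\bibitem{BSV} \'A.~Backhausz, B.~Szegedy, and B.~Vir\'ag.
Ramanujan graphings and correlation decay in local algorithms.
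\emph{Random Structures Algorithms}, 47:424--435, 2015.

\bibitem{BG} A.~Bandyopadhyay and D.~Gamarnik.
Counting without sampling: asymptotics of the log-partition function for certain
statistical physics models.
\emph{Random Structures Algorithms}, 33:452--479, 2008.

\bibitem{BKZZ} J.~Barbier, F.~Krzakala, L.~Zdeborov\'a, and P.~Zhang.
The hard-core model on random graphs revisited.
\emph{J. Phys. Conf. Ser.}, 473:012021, 2013.

\bibitem{BGT} M.~Bayati, D.~Gamarnik, and P.~Tetali.
Combinatorial approach to the interpolation method and scaling limits in sparse
random graphs. \emph{Ann. Probab.}, 41:4080--4115, 2013.

\bibitem{BHK} P.~Buys, J.~van den Heuvel, and R.~J. Kang.
Triangle-free graphs with the fewest independent sets. arXiv:2503.10002, 2025.

\bibitem{CJ} S.~Cambie and J.~Jooken.
Counterexamples to conjectures on the occupancy fraction of graphs.
arXiv:2311.05542, 2023.

\bibitem{CYYZ} X.~Chen, X.~Yang, Y.~Yin, and X.~Zhang.
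Spectral independence beyond total influence on trees and related graphs.
Preprint, 2024.

\bibitem{CWZ} Z.~Chen, C.~Wang, and X.~Zhang.
Zero-freeness for random regular graphs up to the replica symmetry breaking
threshold. arXiv:2610.40510, 2026.

\bibitem{CR} J.~Cutler and A.~J. Radcliffe.
The maximum number of complete subgraphs in a graph with given maximum degree.
\emph{J. Combin. Theory Ser. B}, 104:60--71, 2014.

\bibitem{DJPR} E.~Davies, M.~Jenssen, W.~Perkins, and B.~Roberts.
On the average size of independent sets in triangle-free graphs.
\emph{Proc. Amer. Math. Soc.}, 146:111--124, 2018.

\bibitem{DJ} D.~Dong and V.~Jain.
Optimal girth-dependent bounds for the Bethe approximation of the permanent.
arXiv:2609.02017, 2026.

\bibitem{EHSV} C.~Efthymiou, T.~P. Hayes, D.~\v Stefankovi\v c, and E.~Vigoda.
Optimal mixing via tensorization for random independent sets on arbitrary trees.
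In \emph{Proc. APPROX/RANDOM}, 2023.

\bibitem{FL} S.~Franz and M.~Leone.
Replica bounds for optimization problems and diluted spin systems.
\emph{J. Stat. Phys.}, 111:535--564, 2003.

\bibitem{Friedman} J.~Friedman.
A proof of Alon's second eigenvalue conjecture and related problems.
\emph{Mem. Amer. Math. Soc.}, 195(910), 2008.

\bibitem{GT} D.~Galvin and P.~Tetali.
On weighted graph homomorphisms.
\emph{DIMACS Ser. Discrete Math. Theoret. Comput. Sci.}, 63:97--104, 2004.

\bibitem{Kahn} J.~Kahn.
An entropy approach to the hard-core model on bipartite graphs.
\emph{Combin. Probab. Comput.}, 10:219--237, 2001.

\bibitem{Martin} J.~B. Martin.
Reconstruction thresholds on regular trees.
In \emph{Discrete Random Walks}, DMTCS Proceedings, 2003.

\bibitem{MR} A.~Montanari and M.~Ren.
Free energy of Ising models under a spectral condition. arXiv:2608.06500, 2026.

\bibitem{MRS} A.~Montanari, F.~Ricci-Tersenghi, and G.~Semerjian.
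Solving constraint satisfaction problems through belief propagation-guided
decimation. In \emph{Proc. 45th Allerton Conference}, 2007.

\bibitem{PT} D.~Panchenko and M.~Talagrand.
Bounds for diluted mean-fields spin glass models.
\emph{Probab. Theory Related Fields}, 130:319--336, 2004.

\bibitem{PP} G.~Perarnau and W.~Perkins.
Counting independent sets in cubic graphs of given girth.
\emph{J. Combin. Theory Ser. B}, 133:211--242, 2018.

\bibitem{Ruozzi} N.~Ruozzi.
The Bethe partition function of log-supermodular graphical models.
In \emph{Advances in Neural Information Processing Systems 25}, 2012.

\bibitem{Shearer} J.~B. Shearer.
A note on the independence number of triangle-free graphs.
\emph{Discrete Math.}, 46:83--87, 1983.

\bibitem{SS} A.~Sly and N.~Sun.
Counting in two-spin models on $d$-regular graphs.
\emph{Ann. Probab.}, 42:2383--2416, 2014.

\bibitem{Weitz} D.~Weitz.
Counting independent sets up to the tree threshold.
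In \emph{Proc. 38th STOC}, pages 140--149, 2006.

\bibitem{Wormald} N.~C. Wormald.
Models of random regular graphs.
In \emph{Surveys in Combinatorics, 1999}, pages 239--298. Cambridge University
Press, 1999.

\bibitem{YFW} J.~S. Yedidia, W.~T. Freeman, and Y.~Weiss.
Constructing free-energy approximations and generalized belief propagation
algorithms. \emph{IEEE Trans. Inform. Theory}, 51:2282--2312, 2005.

\bibitem{Zhao} Y.~Zhao.
The number of independent sets in a regular graph.
\emph{Combin. Probab. Comput.}, 19:315--320, 2010.

\end{thebibliography}

\end{document}
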